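\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{fact}{Fact}

\def\p{\mathbb P}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\cO{\mathcal O}
\def\cN{\mathcal N}

\begin{document}

\title[Embedded Fano Manifolds of Large Index]{Embedded Fano Manifolds of Large Index are Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth variety $X\subset\p^N$ with $\omega_X=\cO_X(-d)$ is a complete intersection if $d>(N+1)/2$, and that this bound is optimal. The same conclusion holds with no condition on $N$ if $d\geq\frac34\dim X+1$. For any $d$, the variety $X$ has the rational cohomology of projective space in degrees less than $2d-\dim X$.
\end{abstract}

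\maketitle

Hartshorne conjectured that a smooth variety $X\subset\p^N$ of dimension $n$ and codimension $r$ is a complete intersection if $n>2r$ \cite{H}. The conjecture is open even for Fano manifolds, a case singled out by Ionescu and Russo \cite{IR1}. In this case it is tied to a second expectation: an embedded Fano manifold whose index is a large enough fraction of its dimension should be a complete intersection, with no assumption on the codimension.

The known criteria in arbitrary codimension require information about the equations or the degree of $X$. Bertram, Ein and Lazarsfeld proved that $X$ is a complete intersection if it is cut out, as a scheme, by equations of degree at most $N/2r$ \cite{BEL}. Ionescu and Russo proved the conjecture for manifolds cut out by quadrics \cite{IR2}. Manifolds whose degree is small compared to their dimension are also complete intersections \cite{BV}, \cite{H}, \cite{IR1}. In codimension two, strong criteria involving only the canonical class are available \cite{R}, \cite{BC}.

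\subsection{The index and the equations.} We give a criterion in every codimension which involves only the canonical class.

\begin{theorem}\label{main}
Let $X\subset\p^N$ be a smooth complex projective variety with $\omega_X=\cO_X(-d)$. If $d>(N+1)/2$, then $X$ is a complete intersection.
\end{theorem}

The inequality cannot be weakened. The Grassmannian $G(2,5)\subset\p^9$ has $d=5$, the spinor tenfold $S_{10}\subset\p^{15}$ has $d=8$, and neither is a complete intersection. The hypothesis says that the determinant of the normal bundle is $\cO_X(\nu)$ with $\nu\leq N/2$. Since equations of degree at most $e$ force $\nu\leq re$, the theorem extends the criterion of \cite{BEL}.

Next, we remove the dependence on $N$. This confirms the second expectation above.

\begin{theorem}\label{index}
Let $X\subset\p^N$ be smooth of dimension $n$, with $\omega_X=\cO_X(-d)$. If $d\geq\frac34n+1$, then $X$ is a complete intersection.
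\end{theorem}

In terms of the coindex $c=n+1-d$, the hypothesis reads $n\geq4c$. For fixed $c$ and very large $n$, the conclusion already follows from the boundedness of Fano manifolds of dimension $c$ and the criteria involving the degree. That argument needs $n$ to be exponential in $c$, since an intersection of $c$ quadrics has degree $2^c$.

Theorem \ref{main} also yields a criterion in terms of the degree, in which $X$ is not assumed to be Fano.

\begin{corollary}\label{degree}
Let $X\subset\p^{n+r}$ be smooth and nondegenerate of dimension $n$. If $X$ is not a complete intersection, then
$$\deg X\geq\frac{r(n-r-1)}{2}+2.$$
\end{corollary}

Equality holds for $G(2,5)$ and $S_{10}$, whose degrees are $5$ and $12$.

When the index is closer to $n/2$, many Fano manifolds are not complete intersections. We show that they still satisfy an analogue of Barth's theorem \cite{B}, in which the codimension does not appear.

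\begin{theorem}\label{barth}
Let $X\subset\p^N$ be smooth of dimension $n$, with $\omega_X=\cO_X(-d)$. Then the restriction $H^k(\p^N,\Q)\to H^k(X,\Q)$ is an isomorphism for $k<2d-n$.
\end{theorem}

This is optimal as well. The Betti number $b_{2d-n}$ equals $2$ for even dimensional quadrics, $\p^s\times\p^s$, $G(2,s)$ with $s\geq4$, $S_{10}$ and the Cayley plane. The case $k=2$ is contained in Wi\'sniewski's solution of a conjecture of Mukai \cite{W1}, which we use in the proof.

\subsection{Idea of the proof.} For Theorem \ref{main}, we first find the degrees of the equations, and then the equations themselves. Theorems of Zak and Barth show that the Chern class of the normal bundle is $\prod(1+e_jh)$, where $h$ is the hyperplane class and the $e_j$ are complex numbers. We push the normal bundle forward to the space of lines through a point. The result is a vector bundle of small rank, and this forces the $e_j$ to be positive integers. Consequently $h^0(\cO_X(k))$ is the same as for a complete intersection, and counting dimensions produces equations of degrees $e_j$. To see that their differentials are independent everywhere, we show that the nef threshold of each successive normal bundle is bounded by its Chern roots. Here we study the contractions of a projective bundle, as in the work of Ancona, Peternell and Wi\'sniewski on Fano bundles \cite{APW}.

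For Theorem \ref{barth}, we show that the low degree cohomology of the variety of pairs of collinear points is generated by one copy of $H^\star(X)$ and a hyperplane class. We then compare a class at the three vertices of a triangle of lines. Theorem \ref{index} follows from the other two theorems and Zak's theorem on linear normality.

\vskip.1in
\noindent{\bf Conventions and remarks.}
\begin{itemize}
\item[(i)] We work over $\C$. The variety $X$ is connected and of positive dimension. Cohomology has rational coefficients, extended to $\C$ when we speak of Chern roots.
\item[(ii)] We may replace $\p^N$ by the span of $X$, and all statements are clear for linear spaces. Thus $X$ is always nondegenerate, of codimension $r\geq1$. We write $\cN$ for its normal bundle and put $c=n+1-d$. The bundle $\cN(-1)$ is globally generated with determinant $\cO_X(c)$. By the Kobayashi--Ochiai theorem, $c\geq1$.
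\item[(iii)] $\p(E)$ parametrizes rank one quotients of $E$. Quotients, symmetric powers and exterior powers of nef bundles are nef \cite[\S6.2]{L}.
\item[(iv)] We do not prove Hartshorne's conjecture for Fano manifolds of small index. Nor do we treat Fano manifolds whose fundamental divisor is ample but not very ample.
\end{itemize}

\subsection{Plan of the paper.} Section 1 collects the results about lines and extremal rays that we need. Theorem \ref{main} and Corollary \ref{degree} are proved in Section 2, and Theorems \ref{barth} and \ref{index} in Section 3. The last section lists three questions.

\section{Generalities about lines and extremal rays}

\subsection{Subvarieties of projective space.} We will use the following results about a smooth nondegenerate $X\subset\p^N$ of dimension $n$ and codimension $r$.

\begin{fact}[Barth \cite{B}, Larsen \cite{La}]\label{fbarth}
The restriction $H^k(\p^N)\to H^k(X)$ is an isomorphism for $k\leq n-r$. If $n\geq r+2$, then $\cO_X(1)$ generates the Picard group of $X$.
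\end{fact}

\begin{fact}[Zak \cite{Z}]\label{fzak}
(a) The locus along which a hyperplane is tangent to $X$ has dimension at most $r-1$.

(b) If the secant variety of $X$ is not all of $\p^N$, then its dimension is at least $\frac32n+1$.
\end{fact}

\subsection{Lines through a point.} For $x\in X$, let $F_x$ be the scheme of lines in $X$ passing through $x$. Taking tangent directions at $x$ embeds $F_x$ in $\p^{n-1}$. Let $C_x\subset X$ be the union of these lines. It is a cone over $F_x$, contained in the embedded tangent space of $X$ at $x$.

\begin{lemma}\label{lines}
Assume $2d\geq n+2$. For every $x\in X$, the scheme $F_x$ is nonempty and is locally defined in $\p^{n-1}$ by $c$ equations. In particular, the components of $F_x$ have dimension at least $d-2$, and those of $C_x$ have dimension at least $d-1$.
\end{lemma}

\begin{proof}
By Mori's theorem \cite[V.1.6]{K}, there is a rational curve $C$ through $x$ with $d\,(h\cdot C)\leq n+1<2d$. It must be a line.

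Let $M$ be the scheme of all lines in $X$, and let $U\to M$ be the universal line. At a line $\ell$, the complete local ring of $M$ is the quotient of a power series ring in $h^0(N_{\ell/X})$ variables by $h^1(N_{\ell/X})$ equations \cite[I.2]{K}. We have $\chi(N_{\ell/X})=n+d-3$. Hence each complete local ring of $U$ has a presentation in which the number of variables exceeds the number of equations by $n+d-2$.

The number of variables minus the minimal number of equations does not depend on the presentation. Now $U$ is a closed subscheme of the bundle of tangent directions of $X$, which is smooth of dimension $2n-1$. It is therefore locally defined there by $(2n-1)-(n+d-2)=c$ equations. We conclude by restricting to the fiber over $x$.
\end{proof}

\subsection{Extremal rays of projective bundles.}

\begin{fact}[the cone theorem; Ionescu and Wi\'sniewski, see \cite{W2}]\label{fray}
The cone of curves of a Fano manifold $P$ is spanned by finitely many extremal rays, and each of them can be contracted. If $-K_P\cdot C\geq l$ for all rational curves $C$ in a ray, then the components of the nontrivial fibers of its contraction have dimension at least $l-1$.
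\end{fact}

\begin{lemma}\label{ray}
Assume $n\geq2c$. Let $E$ be a bundle of rank $s\geq1$ on $X$ such that $E(-1)$ is nef, with $c_1(E(-1))=\gamma h$ and $\gamma\leq c$. Let $\xi$ be the tautological class on $P=\p(E)$. Then $\xi$ is ample and $P$ is Fano.

Moreover, let $R$ be an extremal ray of $P$ with $h\cdot R>0$, and define $a$ by $(\xi-ah)\cdot R=0$. Then $\xi-ah$ is numerically trivial on some irreducible subvariety $Y\subset P$ of dimension at least $n-2c$.
\end{lemma}

\begin{proof}
The class $\xi-h$ is nef, and it is ample on the fibers over $X$. Hence every combination of $\xi-h$ and $h$ with positive coefficients is ample. This applies to $\xi$. Since $d-\gamma\geq n+1-2c>0$, it also applies to
$$-K_P=s(\xi-h)+(d-\gamma)h.$$
A curve $C$ in $R$ has $h\cdot C\geq1$, so $-K_P\cdot C\geq n+1-2c$. By Fact \ref{fray}, we may take for $Y$ a component of a nontrivial fiber of the contraction of $R$.
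\end{proof}

\section{Complete intersections}

Until the proof of Theorem \ref{main} is complete, we assume its hypothesis $2d\geq N+2$. Equivalently,
\begin{equation}\label{hyp}
n\geq2c+r.
\end{equation}
Lemmas \ref{lines} and \ref{ray} both apply.

\subsection{The codimension.} We first bound the codimension by the coindex. Closely related uses of Zak's theorem on tangencies appear in \cite{IR1}.

\begin{lemma}\label{codim}
The bundle $\cN(-1)$ is ample, and $r\leq c$.
\end{lemma}

\begin{proof}
The variety $P=\p(\cN)$ consists of the pairs formed by a point of $X$ and a hyperplane tangent to $X$ at that point. The class $\xi-h$ is the pullback of the hyperplane class under the projection $\varphi$ to the dual projective space.

Suppose $\xi-h$ is not ample. Since $P$ is Fano, this class vanishes on an extremal ray $R$, and $h\cdot R=\xi\cdot R>0$. Lemma \ref{ray} gives a subvariety of dimension at least $n-2c\geq r$ contracted by $\varphi$. This contradicts Fact \ref{fzak}(a).

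Thus $\cN(-1)$ is ample. Its restriction to a line has rank $r$ and degree $c$, so $r\leq c$.
\end{proof}

It follows from \eqref{hyp} that $n\geq3r$. By Fact \ref{fbarth}, $c_i(\cN)$ is a multiple of $h^i$ for every $i\leq r$. We may therefore write
\begin{equation}\label{roots}
c(\cN)=\prod_{j=1}^r(1+e_jh),\qquad e_j\in\C,\qquad\sum_{j=1}^r(e_j-1)=c.
\end{equation}

\subsection{The Chern roots.}

\begin{lemma}\label{integers}
The numbers $e_j$ are positive integers.
\end{lemma}

\begin{proof}
Fix $x\in X$. By Lemma \ref{lines}, there is a smooth projective variety $B$ of dimension $d-2$ with a map to $F_x$ that is generically finite onto its image. Let $L$ be the pullback of $\cO_{\p^{n-1}}(1)$ to $B$, and put $\psi=c_1(L)$. Then $\psi^{d-2}\neq0$. The family of lines over $B$ is
$$\pi:\p(\cO\oplus L)\to B,\qquad f:\p(\cO\oplus L)\to X,$$
and $f^\star\cO_X(1)$ is the tautological line bundle.

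On each line, $\cN(-1)$ is nef of degree $c$. Hence the restriction of $\cN(-2)$ has $h^1=0$ and $h^0=c$. Therefore
$$W=\pi_\star f^\star\cN(-2)$$
is a vector bundle of rank $c$, and the higher direct image vanishes.

We compute its Chern character. For every complex number $b$,
$$\pi_\star\left(\exp((b-1)f^\star h)\cdot\operatorname{td}(T_\pi)\right)=\frac{\exp(b\psi)-1}{\exp(\psi)-1},$$
where the right side is expanded as a power series. Indeed, for a positive integer $b$ both sides equal $\operatorname{ch}\operatorname{Sym}^{b-1}(\cO\oplus L)$, and both are polynomials in $b$. By Grothendieck--Riemann--Roch and \eqref{roots},
$$\operatorname{ch}W=\sum_{j=1}^r\frac{\exp((e_j-1)\psi)-1}{\exp(\psi)-1}.$$
In particular, each $c_i(W)$ is a multiple of $\psi^i$. As $W$ has rank $c$, we can write $c(W)=\prod_{i=1}^c(1+a_i\psi)$ with $a_i\in\C$. Since $\psi^{d-2}\neq0$, we obtain the congruence of power series
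$$\sum_{i=1}^c\exp(a_it)\equiv\sum_{j=1}^r\frac{\exp((e_j-1)t)-1}{\exp(t)-1}\pmod{t^{d-1}}.$$
Multiplying by $\exp(t)-1$ gains one order:
$$r+\sum_{i=1}^c\exp((a_i+1)t)\equiv\sum_{i=1}^c\exp(a_it)+\sum_{j=1}^r\exp((e_j-1)t)\pmod{t^{d}}.$$
In other words, the two lists
\begin{equation}\label{lists}
(a_1+1,\ldots,a_c+1,0,\ldots,0)\quad\text{and}\quad(a_1,\ldots,a_c,e_1-1,\ldots,e_r-1),
\end{equation}
each of length $c+r$, have the same power sums up to degree $d-1$. By \eqref{hyp}, $d-1=n-c\geq c+r$. Newton's identities show that the lists agree up to order.

We now count the entries of \eqref{lists} which are not integers. The $a_i$ contribute equally to the two lists, so all the $e_j$ are integers. Next we count the negative integers:
$$\#\{i:a_i\in\Z,\ a_i\leq-2\}=\#\{i:a_i\in\Z,\ a_i\leq-1\}+\#\{j:e_j\leq0\}.$$
The last term must vanish.
\end{proof}

From now on, $e_1\leq\ldots\leq e_r$. Let $X'\subset\p^N$ be a smooth complete intersection of these degrees. By \eqref{roots}, $X'$ is Fano, and the Todd classes of $X$ and $X'$ are given by the same power series in $h$. Their Hilbert polynomials are therefore proportional. They are equal, because both take the value $1$ at $0$. Kodaira vanishing gives
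\begin{equation}\label{hilbert}
\sum_{k\geq0}h^0(\cO_X(k))\,z^k=\frac{\prod_{j=1}^r(1-z^{e_j})}{(1-z)^{N+1}}.
\end{equation}

\subsection{Nefness.} The next lemma turns information about Chern roots into positivity.

\begin{lemma}\label{nef}
Let $0\leq j<r$. Let $E$ be a bundle of rank $r-j$ on $X$ with $c(E)=\prod_{i>j}(1+e_ih)$. If $E(-1)$ is nef, then $E(-e_{j+1})$ is nef.
\end{lemma}

\begin{proof}
We have $\sum_{i>j}(e_i-1)\leq c$ by \eqref{roots} and Lemma \ref{integers}, so Lemma \ref{ray} applies to $E$. Suppose $\xi-e_{j+1}h$ is not nef on $\p(E)$. Then it is negative on an extremal ray $R$. Since $\xi$ is ample, $h\cdot R>0$, and $(\xi-ah)\cdot R=0$ for some $a$ with $0<a<e_{j+1}$.

Let $Y$ be given by Lemma \ref{ray}. Its dimension $y$ satisfies $y\geq n-2c\geq r-j$. The ample class $\xi$ is numerically equal to $ah$ on $Y$, so $h^y\cdot Y>0$. We intersect the projective bundle relation $\prod_{i>j}(\xi-e_ih)=0$ with $h^{y-r+j}\cdot Y$, and find
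$$\prod_{i>j}(a-e_i)\cdot(h^y\cdot Y)=0.$$
This is impossible, since $a<e_i$ for all $i>j$.
\end{proof}

\subsection{The main result.} We construct forms $f_1,\ldots,f_r$ vanishing on $X$, with $\deg f_i=e_i$, such that for each $j$:
\begin{itemize}
\item[(a)] the map $(df_1,\ldots,df_j):\cN\to\bigoplus_{i\leq j}\cO_X(e_i)$ is surjective;
\item[(b)] its kernel $\cN_j$ has the property that $\cN_j(-1)$ is nef.
\end{itemize}
Both conditions hold for $j=0$.

Assume $f_1,\ldots,f_j$ have been found, and let $X_j\subset\p^N$ be the scheme they define. By (a), $X_j$ is smooth of codimension $j$ along $X$, and $\cN_j$ is the normal bundle of $X$ in $X_j$. Every component of $X_j$ has dimension at least $N-j\geq n\geq r$, so it meets $X$. Since $X$ is connected and lies in the smooth locus, there is only one component. Thus $X_j$ is an irreducible and generically reduced complete intersection, and so it is integral.

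If $j=r$, it follows that $X=X_r$, which proves Theorem \ref{main}.

Suppose $j<r$, and put $e=e_{j+1}$. The series \eqref{hilbert} is the Hilbert series of $X_j$ multiplied by $\prod_{i>j}(1-z^{e_i})$. Comparing the coefficients of $z^e$, we get
$$h^0(\cO_{X_j}(e))>h^0(\cO_X(e)).$$
Sections of $\cO_{X_j}(e)$ lift to $\p^N$. Hence there is a form $f_{j+1}$ of degree $e$ which vanishes on $X$ but not on $X_j$.

Let $\mu\geq1$ be its order of vanishing along $X$ inside $X_j$. Its leading term is a nonzero section of $\operatorname{Sym}^\mu(\cN_j^\vee)(e)$. Setting $V=\cN_j(-e)$, we regard this section as a nonzero map
\begin{equation}\label{leading}
\operatorname{Sym}^\mu(V)\otimes\cO_X((\mu-1)e)\to\cO_X.
\end{equation}
By (a) and \eqref{roots}, $c(\cN_j)=\prod_{i>j}(1+e_ih)$. Therefore $V$ is nef, by (b) and Lemma \ref{nef}.

Pull \eqref{leading} back to the normalization of a curve on which it does not vanish identically. Its image is a quotient line bundle of degree at most $0$. If $\mu\geq2$, the source is ample, and this is impossible. So $\mu=1$.

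If the map $V\to\cO_X$ vanished at some point, we could choose the curve through that point. The image would then have negative degree, contradicting the nefness of $V$. Hence $df_{j+1}:V\to\cO_X$ is surjective. This proves (a) for $j+1$.

Finally, the kernel of $V\to\cO_X$ is $\cN_{j+1}(-e)$. By the Koszul complex it is a quotient of $\Lambda^2V$, so it is nef. As $e\geq1$, this proves (b) for $j+1$. The induction is complete, and so is the proof of Theorem \ref{main}. \qed

\subsection{The degree.} We now prove Corollary \ref{degree}. If $n\leq r+1$, the claimed bound is at most $2$ and there is nothing to prove. Otherwise, Fact \ref{fbarth} gives $\omega_X=\cO_X(-d)$ for some integer $d$. Since $X$ is not a complete intersection, Theorem \ref{main} gives $2c\geq n-r+1$. It is thus enough to show that
$$\deg X\geq r(c-1)+2.$$

We use Castelnuovo's argument. A general curve section $C\subset\p^{r+1}$ of $X$ has $\omega_C=\cO_C(c-2)$. A general hyperplane section of $C$ consists of $\deg X$ points in linearly general position in $\p^r$. If $\deg X\leq r(c-1)+1$, these points impose independent conditions on forms of degree $c-1$. Then the map
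$$H^1(\cO_C(c-2))\to H^1(\cO_C(c-1))$$
is injective. But its source is one dimensional and its target is zero. \qed

\section{Cohomology in low degrees}

We no longer assume \eqref{hyp}. Put
$$m=2d-n-2=n-2c,$$
so that Theorem \ref{barth} concerns the degrees $k\leq m+1$. Fano manifolds have $H^1=0$, so we may assume $m\geq1$. Then Lemma \ref{lines} applies, and so does the following fact.

\begin{fact}\label{fchain}
A Fano manifold of dimension $n$ and index greater than $(n+2)/2$ has Picard number one \cite{W1}. If a projective manifold of dimension $n$ and Picard number one is covered by lines, then any two of its points are joined by a chain of at most $n$ lines \cite[IV.4.14]{K}.
\end{fact}

The second statement is proved in \cite{K} for general points. It extends to all points because the space of chains is proper.

\subsection{Subschemes with few local equations.} The schemes $F_x$ may be singular or of excess dimension. We need a version of Barth's theorem for them. For local complete intersections it is due to Ogus \cite{O}. The join argument of Deligne and Fulton--Lazarsfeld \cite[\S9]{FL} also covers our case, and we include it.

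\begin{fact}[{\cite[\S4.1]{BBD}}]\label{fperv}
Let $D^{\geq0}$ denote the nonnegative part of the perverse $t$-structure.

(a) If $J$ is locally defined by $q$ equations in a manifold of dimension $l$, then $\Q_J[l-q]\in D^{\geq0}$.

(b) If $\iota$ is a locally closed embedding, then $R\iota_\star$ preserves $D^{\geq0}$.

(c) If $A$ is affine and $K\in D^{\geq0}$, then $H^i_c(A,K)=0$ for $i<0$.
\end{fact}

For a closed subset $F$ of a projective space, we write $\widehat F$ for its affine cone with the origin removed.

\begin{lemma}\label{join}
Let $F\subset\p^s$ be closed, nonempty and locally defined by $c$ equations. Then the reduced cohomology $\widetilde H^i(\widehat F)$ vanishes for $i\leq s-2c$.
\end{lemma}

\begin{proof}
Let $\Omega\subset\p^{2s+1}$ be the open set of points $[u:v]$ with $u,v\in\C^{s+1}\setminus0$. The subset $J=(\widehat F\times\widehat F)/\C^\star$ is closed in $\Omega$ and locally defined by $2c$ equations. Let $\iota:J\to\p^{2s+1}$ be the inclusion.

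The linear space $\Lambda=\{u=v\}$ is contained in $\Omega$. Hence
$$H^i(J,J\cap\Lambda)=H^i_c(\p^{2s+1}\setminus\Lambda,\,R\iota_\star\Q_J).$$
By Fact \ref{fperv}, the compactly supported cohomology of $R\iota_\star\Q_J$ on an affine open set vanishes in degrees less than $2s+1-2c$. The complement of $\Lambda$ is covered by $s+1$ affine open sets. By the Mayer--Vietoris spectral sequence, the group above vanishes for $i\leq s-2c$.

The Gysin sequence gives the same vanishing for the cohomology of $\widehat F\times\widehat F$ relative to its diagonal. So restriction to the diagonal is injective in these degrees. For $\beta\in H^i(\widehat F)$, it follows that $\beta\otimes1=1\otimes\beta$. This means that $\beta$ is zero in reduced cohomology.
\end{proof}

\subsection{Pairs of collinear points.} Let
$$\Gamma=\{(x,y)\in X\times X:\ y\in C_x\}.$$
This is a closed symmetric subset which contains the diagonal. We write $p_1,p_2$ for its projections to $X$, and $h_i=p_i^\star h$.

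\begin{lemma}\label{pairs}
The restriction $H^k(X\times\p^N)\to H^k(\Gamma)$ is surjective for $k\leq m+1$.
\end{lemma}

\begin{proof}
By Lemmas \ref{lines} and \ref{join}, $\widetilde H^i(\widehat F_x)=0$ for $i\leq m-1$ and for every $x$. The affine cone over $C_x$ is the product of $\C$ and the affine cone over $F_x$. Hence $\widehat C_x$ has the homotopy type of the double suspension of $\widehat F_x$, and $\widetilde H^i(\widehat C_x)=0$ for $i\leq m+1$.

It follows that $H^i(\C^{N+1}\setminus0,\widehat C_x)=0$ for $i\leq m+2$. By the Gysin sequence and induction on $i$, we get $H^i(\p^N,C_x)=0$ in the same range. The fibers of $p_1:\Gamma\to X$ are the cones $C_x$. Proper base change and the Leray spectral sequence now give $H^i(X\times\p^N,\Gamma)=0$ for $i\leq m+2$.
\end{proof}

\subsection{Triangles of lines.} We prove Theorem \ref{barth}. The restriction from $\p^N$ is injective in the relevant degrees, so only surjectivity is at issue. Let $\alpha\in H^k(X)$ with $1\leq k\leq m+1$. By induction, we may assume that all classes of lower degree are polynomials in $h$.

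By Lemma \ref{pairs} and the K\"unneth formula, $p_2^\star\alpha$ is the sum of a class $p_1^\star\alpha'$ and a polynomial in $h_1,h_2$. Restricting to the diagonal shows that $\alpha-\alpha'$ is a polynomial in $h$. Hence
\begin{equation}\label{cocycle}
p_2^\star\alpha-p_1^\star\alpha=g(h_1,h_2)\quad\text{on }\Gamma.
\end{equation}
Here $g=0$ if $k$ is odd, and $g(s,t)$ is homogeneous of degree $j$ if $k=2j$.

We claim that we can arrange $g=0$ in the even case too. Using the involution of $\Gamma$, we may assume that $g$ is antisymmetric. Subtracting a multiple of $h^j$ from $\alpha$ changes $g$ by a multiple of $t^j-s^j$. So we may also assume that $g(s,0)=g(0,t)=0$.

Fix $x\in X$ and an irreducible component $S$ of $C_x$. Its dimension $a$ satisfies $a\geq d-1\geq m$. For $u\in S$, the intersection $C_u\cap C_x$ contains $x$. Since $X$ is smooth, this intersection has dimension at least $2(d-1)-n=m$. Therefore the closed set
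$$\{(u,v):\ u\in S,\ v\in C_u\cap C_x\}\subset\Gamma$$
has an irreducible component $Z$ which maps onto $S$ and has dimension $a+b$ with $b\geq m$. On $Z$ we have
$$h_1^{a+1}=0,\qquad h_1^ah_2^b\cdot Z>0.$$

There are three maps $Z\to\Gamma$, sending $(u,v)$ to $(x,u)$, $(u,v)$ and $(v,x)$. We pull back \eqref{cocycle} by each of them and add. The left sides cancel, and we obtain
$$0=g(0,h_1)+g(h_1,h_2)+g(h_2,0)=g(h_1,h_2)\quad\text{on }Z.$$
Suppose $g\neq0$, and let $\lambda s^it^{j-i}$ be its nonzero term with the least $i$. Since $2j\leq m+1$ and $m\geq1$, we have $j\leq m\leq\min(a,b)$. We may thus multiply the last relation by $h_1^{a-i}h_2^{b-j+i}$. This gives $\lambda\,h_1^ah_2^b\cdot Z=0$, a contradiction. The claim is proved.

We now have $p_1^\star\alpha=p_2^\star\alpha$ on $\Gamma$. Let $T\subset X^{n+1}$ be the set of sequences $(x_0,\ldots,x_n)$ with $x_0=x$ and $(x_{i-1},x_i)\in\Gamma$ for all $i$. The pullbacks of $\alpha$ under the $n+1$ projections $T\to X$ are all equal. They vanish, because the first projection is constant. The last projection is surjective by Fact \ref{fchain}, and a surjection from a projective scheme to a projective manifold is injective on rational cohomology. Hence $\alpha=0$, so the original class was a polynomial in $h$. This proves Theorem \ref{barth}. \qed

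\subsection{Removing the condition on the codimension.} We prove Theorem \ref{index}. Its hypothesis is $n\geq4c$. The passage from a large index to a small codimension through the secant variety is known, see \cite{HK} and \cite{IR1}. We give a short derivation from Theorem \ref{barth}.

By Lemma \ref{lines}, each cone $C_x$ contains a subvariety of codimension $c$ in $X$. Since $2c\leq m$, Theorem \ref{barth} shows that the class of this subvariety is a positive multiple of $h^c$. As $h^{2c}\neq0$, any two cones $C_x$ and $C_y$ meet. Their intersection has dimension at least $n-2c$, and it lies in the embedded tangent spaces at both $x$ and $y$.

These tangent spaces therefore span a linear space of dimension at most $n+2c$. By Terracini's lemma, the secant variety of $X$ has dimension at most $n+2c\leq\frac32n$. By Fact \ref{fzak}(b), it is all of $\p^N$. Thus $N\leq n+2c$, and
$$2d=2n+2-2c\geq n+2c+2\geq N+2.$$
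Theorem \ref{main} shows that $X$ is a complete intersection. \qed

\section{Some Open Questions}

The bounds in Theorems \ref{main} and \ref{barth} are optimal, but we do not expect this of Theorem \ref{index}. The examples $G(2,5)$ and $S_{10}$ have $n=3c$ and $n=3c+1$. Together with the results of \cite{IR2} on manifolds cut out by quadrics, they suggest the first question.

\begin{question}
Does Theorem \ref{index} hold under the weaker hypothesis $n\geq3c+2$?
\end{question}

\begin{question}
Are $G(2,5)$ and $S_{10}$ the only manifolds with $d=(N+1)/2$ which are not complete intersections?
\end{question}

Finally, the proof of Theorem \ref{barth} relies on the fact that a line is determined by its tangent direction at a point. This can fail for minimal rational curves on other Fano manifolds, although the conclusion for $k=2$ remains true \cite{W1}.

\begin{question}
Does every Fano manifold of dimension $n$ and index $d$ have the rational cohomology of projective space in degrees less than $2d-n$?
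\end{question}

\end{document}
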